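\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathfrak G}
\newcommand{\mc}{\mathfrak c}
\newcommand{\mk}{\mathfrak k}
\newcommand{\mm}{\mathfrak m}
\newcommand{\hL}{\widehat L}
\newcommand{\bx}{\boxtimes}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Map}{Map}

\begin{document}
\title[Simple Lie algebras and polynomial growth]{Classification of finitely generated simple Lie subalgebras of associative algebras of polynomial growth}
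\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a finitely generated simple complex Lie algebra. We prove that $L$ embeds in an associative algebra of finite Gelfand--Kirillov dimension if and only if $L$ is a Lie algebra of vector fields on a smooth affine variety, or $L$ arises by Herstein's construction from a simple associative algebra of finite Gelfand--Kirillov dimension. No grading is assumed. Consequently, if $L$ is $\Z^d$-graded, has polynomial growth and admits a nontrivial bounded graded module, then $L$ is finite dimensional, of Cartan type, or of Herstein type.
\end{abstract}
\maketitle

\noindent{\em 2020 Math. Subj. Class.:} 17B65, 17B60, 17B66, 17B10, 16P90, 17C10

\section{Introduction}

Let $L$ be a finitely generated simple Lie algebra over $\C$. We ask when $L$ has a nontrivial representation whose operators generate an associative algebra of polynomial growth. Two sources of examples are classical. Vector fields on an affine variety lie in its ring of differential operators. Commutators of a simple associative algebra, or of its skew elements, form a simple Lie algebra modulo the center \cite{H}. Both sources are visible in the derivation algebra $\Der(\C_q)$ of a quantum torus \cite{BGK}. For $q=1$ this is the Witt algebra, and for generic $q$ its inner derivations form a simple Lie algebra of the second kind.

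Billig and Futorny \cite{BF} classified the irreducible bounded weight modules over Witt algebras, and Liu and Zhao \cite{LZ} did so for $\Der(\C_q)$ with $q$ rational. In both papers the modules are annihilated by certain quadratic elements, the differentiators, and the enveloping algebra acts through a quotient of polynomial growth. For the rank one Witt algebra every proper quotient of the enveloping algebra has polynomial growth \cite{IS}. Such results treat one family of Lie algebras at a time. They leave open which Lie algebras have small representations at all.

The known classifications of simple Lie algebras start from additional structure. This may be a subalgebra of finite codimension (Cartan, see \cite{G}), a $\Z$-grading of polynomial growth \cite{M1}, a multiplicity one lattice grading \cite{IM}, a finite grading \cite{Z3}, the standard identity of degree five \cite{R}, or a suitable filtration of linear growth \cite{M2}. The result closest to ours is due to Bahturin, Baranov and Zalesski \cite{BBZ}. They showed that infinite dimensional simple Lie subalgebras of locally finite associative algebras come from Herstein's construction. That is the case of Gelfand--Kirillov dimension zero, where no infinite dimensional subalgebra is finitely generated.

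We prove that the two classical sources are the only ones, see Theorem \ref{main}. It follows that, among finitely generated simple $\Z^d$-graded Lie algebras of polynomial growth, nontrivial bounded modules exist only in finite dimension, in Cartan type and in Herstein type, see Theorem \ref{bounded}. We do not classify the associative algebras, or the dense subalgebras of Cartan's algebras, that occur.

The difficulty is that $L$ may have no ad-nilpotent or ad-semisimple elements. If $L$ does not consist of vector fields, we first show that no symmetric quadratic element annihilates its adjoint module (Proposition \ref{quadratic}). We then use polynomial growth to construct an ``extension of scalars'' over which $L$ acquires ad-nilpotent elements. Zelmanov's theory of prime Jordan pairs supplies an associative algebra $A$ containing a central extension of $L$ (Proposition \ref{envelope}). A second extension of scalars provides substitutes for orthogonal idempotents, and with them we identify $L$ inside $A$ (Proposition \ref{ideal}).

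Vector spaces and tensor products are over $\C$ unless another field is named, and $\N$ is the set of positive integers. We abbreviate Gelfand--Kirillov to GK.

\section{Notation and the main results}

We begin with notation and the known results that will be used.

Fix a finite dimensional generating subspace $X$ of $L$. Let $L(n)$ be the span of the commutators of length at most $n$ in $X$, and put $\ell_n=\dim L(n)$. We say that $L$ has \emph{polynomial growth} if $\ell_n$ is bounded by a polynomial in $n$. Note that $L=[X,L]$. Put $U=U(L)$. For a quotient $R$ of $U$, let $R_j$ be the image of the $j$th term of the PBW filtration, and let $R(n)$ be the span of the words of length at most $n$ in $X$. The image of $U$ in $\End(L)$ is denoted by $\E$. We regard $S^2L$ as the space of symmetric tensors in $L\otimes L$.

A simple module over an algebra of countable dimension has only scalar endomorphisms. By the density theorem, $L^{\otimes k}$ is therefore a simple $U^{\otimes k}$-module, and $L_\K=L\otimes\K$ is simple for each field $\K\supset\C$. For the same reason, if $R$ is a primitive algebra of countable dimension, then $R\otimes R^{op}$ acts faithfully on $R$.

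If a unital algebra $R$ is generated by a nonzero finitely generated perfect Lie algebra $H$, then $H$ acts nontrivially on some simple $R$-module. Indeed, one may take a simple quotient of the finitely generated idempotent left ideal $RH$.

\begin{definition}
A Lie algebra is of \emph{Cartan type} if it is isomorphic to a dense subalgebra of one of the Lie algebras $W_n,S_n,H_n,K_n$ of formal vector fields. It is of \emph{Herstein type over $A$} if it is isomorphic to the quotient of $[A,A]$ or of $[K,K]$ by its center. Here $A$ is a simple associative algebra, not necessarily unital, and $K$ is the space of skew elements for a linear involution of $A$.
\end{definition}

\begin{lemma}\label{classical}
\emph{(a) (See \cite{G})} An infinite dimensional simple Lie algebra with a proper subalgebra of finite codimension is of Cartan type.

\emph{(b) (See \cite{H})} Let $A$ be an infinite dimensional simple algebra with centroid $\C$. A noncentral Lie ideal of $A$ contains $[A,A]$. If $A$ has an involution, a noncentral Lie ideal of $K$ contains $[K,K]$.
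\end{lemma}

Part (a) is Cartan's classification, applied to the completion at a maximal subalgebra of finite codimension. The two nonsimple primitive families have no perfect dense subalgebras.

A subspace $B$ of a Lie algebra $H$ is an \emph{abelian inner ideal} if $[B,B]=0$ and $[B,[B,H]]\subset B$. In that case
\begin{equation}\label{pair}
V=(V^+,V^-)=\big(B,\ H/\{y\mid[B,[B,y]]=0\}\big)
\end{equation}
is a Jordan pair with products $\{x,y,x'\}=[[x,y],x']$, see \cite{FGGN}. We write $Q_{x,x'}y=\{x,y,x'\}$ and $Q_x=\frac12Q_{x,x}$. For $b\in V^+$, the \emph{local algebra} $V_b=V^-/\ker Q_b$ is a Jordan algebra with operators $U_{y,y'}=Q_{y,y'}Q_b$ and $U_y=\frac12U_{y,y}$. The fundamental formula reads
\begin{equation}\label{fund}
Q_{Q_by,Q_by'}=Q_bU_{y,y'}.
\end{equation}
A Jordan system is \emph{strongly prime} if it is prime and nondegenerate. The \emph{universal envelope} of $V$ is the associative algebra generated by $V^+\oplus V^-$ with the relations $V^\pm V^\pm=0$ and $xyx'+x'yx=\{x,y,x'\}$. It is $\Z$-graded with $V^\pm$ in degree $\pm1$, and reversal of words is an involution $*$.

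\begin{lemma}\label{jordan}
\emph{(a) (See \cite{K})} If $(\ad x)^k=0$ in a Lie algebra $H$ and $k\ge4$, then $(\ad x')^{k-1}=0$ for all $x'\in(\ad x)^{k-1}H$.

\emph{(b) (See \cite{Be})} If $(\ad x)^3=0$, then $[x,[x,H]]$ is an abelian inner ideal.

\emph{(c) (See \cite{Mc,Z1})} A nonzero ideal of a strongly prime Jordan system is strongly prime. A strongly prime Jordan PI-algebra has nonzero center.

\emph{(d) (See \cite{Z2,D1,D2,DM})} Let $V$ be a strongly prime Jordan pair with a local algebra that is not PI. Then $V$ embeds in its universal envelope. Moreover $V$ has a nonzero ideal $I$, stable under all derivations, which is closed under the operations $x_1\cdots x_n+x_n\cdots x_1$ for odd $n$.
\end{lemma}

In (d) the pair is of hermitian type, and $I$ is the set of values of a hermitian $T$-ideal. See also \cite[Section 5]{MP}.

\begin{lemma}\label{prime}
\emph{(a) (See \cite[3.3.2]{Di})} If $L$ acts on an associative algebra by derivations, the largest $L$-stable ideal inside a prime ideal is prime.

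Let $\mathcal P$ be a prime algebra with symmetric Martindale ring $\mathcal Q$ and extended centroid $\mathcal C$.

\emph{(b) (Martindale, see \cite{BMM})} If $a_i,b_i\in\mathcal Q$ and $\sum a_ipb_i=0$ for all $p\in\mathcal P$, then $\sum a_i\otimes_{\mathcal C}b_i=0$.

\emph{(c) (Kharchenko, see \cite{BMM})} Let $L$ act on $\mathcal P$ by derivations. Choose in $L$ an ordered $\mathcal C$-basis of $\mathcal CL$ modulo the inner derivations of $\mathcal Q$. Each element of $U_j$ acts as a combination of ordered monomials $\Delta$ of degree at most $j$, with left and right coefficients in $\mathcal Q$. In a multilinear identity of $\mathcal P$ with such coefficients, the expressions $\Delta(p)$ may be replaced by independent variables.
\end{lemma}

Our main results are the following.

\begin{theorem}\label{main}
For a finitely generated simple complex Lie algebra $L$, the following conditions are equivalent.
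\begin{enumerate}
\item $L$ embeds in an associative algebra of finite GK dimension.
\item $L$ is a quotient of a Lie subalgebra of such an algebra.
\item Either
\begin{itemize}
\item[(a)] $L$ is a Lie algebra of regular vector fields on a smooth affine variety, or
\item[(b)] $L$ is of Herstein type over a finitely generated simple algebra of finite GK dimension.
\end{itemize}
\end{enumerate}
In case \emph{(a)}, $L$ is finite dimensional or of Cartan type.
\end{theorem}

\begin{theorem}\label{bounded}
Let $L$ be a finitely generated simple $\Z^d$-graded Lie algebra of polynomial growth. Suppose that $L$ acts nontrivially on a $\Z^d$-graded module whose components have bounded dimension. Then $L$ is finite dimensional, of Cartan type, or of Herstein type over an algebra of finite GK dimension.
\end{theorem}

\section{Proof of Theorem \ref{main}}

The two cases of the theorem are separated by the PBW filtration.

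\begin{lemma}\label{dichotomy}
Let $R=U/J$ with $J\cap L=0$. Then one of the following holds.
\begin{itemize}
\item[(i)] $L$ embeds in the quotient $O$ of $\gr R$ by a minimal prime ideal, and $O$ is a Poisson algebra.
\item[(ii)] $R=R_m$ for some $m$, and $R$ has polynomial growth if $L$ does.
\end{itemize}
If $R$ has finite GK dimension and \emph{(i)} holds, then $L$ is as in Theorem \ref{main}\emph{(3)(a)}.
\end{lemma}

\begin{proof}
Suppose that some $x\in L$ is not nilpotent in $\gr R$. A minimal prime ideal avoiding $x$ is $L$-stable by Lemma \ref{prime}(a), and so it meets $L$ trivially. This gives (i).

Otherwise there is $k$ with $x^k\in J+U_{k-1}$ for all $x$ in a basis of $X$. Let $U_j(w)$ be the span of the products of at most $j$ elements $y_i\in L(w_i)$ with $\sum w_i\le w$. In a differential polynomial ring, $(x')^{2k-1}$ lies in the differential ideal generated by $x^k$. The relation expressing this may be taken homogeneous in $x$ and in the derivation. Apply it to $\ad y$ and polarize in $y$. We obtain
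\[
[y_1,x]\cdots[y_{2k-1},x]\in J+U_{2k-2}\Big(\sum w_i+c\Big),\qquad y_i\in L(w_i),
\]
for a constant $c$. Put $m=(2k-2)\dim X$. There is $c'$ with $L(w)\subset[X,L(w+c')]$ for all $w$. The pigeonhole principle now gives a constant $c''$ with $U_j(w)\subset J+U_{j-1}(w+c'')$ for $j>m$. Hence $U(n)\subset J+U_m((1+c'')n)$, which gives (ii).

Assume finally that (i) holds and that $R$ has finite GK dimension. Elements of $L$ that are algebraically independent in $O$ have linearly independent ordered monomials in $R$. So $O$ has a finite transcendence basis $x_1,\dots,x_d\in L$. The field generated by the $x_i$ and the spaces $[X,x_i]$ is finite over $\C(x_1,\dots,x_d)$. It is thus stable under $X$, and hence under $L$. The action on it is nontrivial, since the action on $O$ is. Take an affine model of this field, and invert one element so that the model becomes smooth and $X$-stable. Then $L$ acts faithfully on it by regular vector fields.
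\end{proof}

Until the final proof in this section, we assume that
\begin{equation}\label{standing}
\dim L=\infty,\qquad \E\text{ has polynomial growth},\qquad \E=\E_m.
\end{equation}

Call a multilinear map $\psi:V^p\to W$ \emph{small} if there is a constant $C$ such that
\[
\dim\operatorname{span}\psi(Y_1,\dots,Y_p)\le C\,d_1\cdots d_p/\min_i d_i
\]
whenever $Y_i\subset V$ are subspaces with $\dim Y_i\le d_i\in\N$. The small maps form a subspace. For $p=1$ they are the maps of finite rank, and in that case the next lemma is Amitsur's \cite{A}. The lemma holds over any field of characteristic zero.

\begin{lemma}\label{separate}
Let $E$ be a finite dimensional space of multilinear maps $V^p\to W$ with no nonzero small member. Then evaluation at some point of $V^p$ is injective on $E$.
\end{lemma}

\begin{proof}
Choose a point $y^0$ where evaluation has maximal rank, and let $\psi\in E$ vanish at $y^0$. For any $y\in V^p$, evaluation at $(y_i^0+\epsilon_iy_i)_i$ has constant rank over the power series ring in the $\epsilon_i$. So $\psi$ is the constant term of an element of its kernel. The coefficient of $\epsilon_1\cdots\epsilon_p$ expresses $\psi(y)$ as a sum of values of members of $E$ at points obtained from $y$ by replacing at least one $y_i$ by $y_i^0$. Hence $\psi$ is small, and $\psi=0$.
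\end{proof}

\begin{lemma}\label{codim}
Let $x\in L$, $C\in\N$, and let $\K\supset\C$ be a field. There is a finite dimensional subspace $W\subset L$ with the following property. For every $\K$-subspace $W_0\subset W_\K$ of codimension at most $C$, there is $y\in L_\K$ with $x\in W_0+[y,W_0]$.
\end{lemma}

\begin{proof}
First, for any field $\K'\supset\C$, the algebra $L_{\K'}$ has no proper subalgebra $H_0$ of finite codimension. Otherwise put $H_{j+1}=\{h\in H_j\mid[L,h]\subset H_j\}$. These are ideals of $H_0$, and $H_j/H_{j+1}$ embeds in $\Hom_{\K'}(L_{\K'}/H_0,L_{\K'}/H_j)$. So $H_m\ne0$. But $\E H_m\subset H_0$ by \eqref{standing}, contrary to simplicity.

Next let $L_0\subset L_{\K'}$ be a subspace of finite codimension. For $0\ne\chi\in L_0^\perp$, the map $y\mapsto\chi\circ\ad y$ has infinite rank, since its kernel is a proper subalgebra. By Lemma \ref{separate} there is one $y$ with $\chi\circ\ad y\notin L_0^\perp$ for all such $\chi$. This means that $L_{\K'}=L_0+[y,L_0]$.

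Suppose that the assertion fails for every $W=L(n)$. Each offending subspace is cut out by $C$ linear forms. Their ultralimits cut out a subspace $L_0\subset L_{\K'}$, where $\K'$ is an ultrapower of $\K$. An equation $x=w+[y,w']$ with $w,w'\in L_0$ then gives a solution for almost all $n$, a contradiction.
\end{proof}

We now introduce a rank function, in the spirit of \cite{E}. Let $\omega$ be a nonprincipal ultrafilter on $\N$. Limits and the symbol $o(\cdot)$ refer to $\omega$. Let $M_1,\dots,M_k$ be $L$-modules with finite dimensional subspaces $F_{i,n}\subset M_i$. Assume that $\dim F_{i,n}\to\infty$ and that
\[
\dim(F_{i,n}+WF_{i,n})/\dim F_{i,n}\to1
\]
for each finite dimensional $W\subset U$. Put $P=U^{\otimes k}$ and $F_n=\bigotimes_iF_{i,n}$, and fix $q\in\N$. For a finite dimensional subspace $T\subset P^q$ we have $TF_n\subset(\bigotimes_iM_i)^q$, and we set
\[
\rk T=\lim\dim(TF_n)/\dim F_n\le q.
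\]
For an arbitrary subspace take the supremum over its finite dimensional subspaces. Put $\rk(T|T')=\rk(T+T')-\rk T'$. This is subadditive in $T$ and decreases as $T'$ grows. Moreover $\rk(TP)=\rk T$, and $\rk(pT|pT')\le\rk(T|T')$ for $p\in P$.

For $x\in L$, let $x^{(i)}\in P$ be its copy in the $i$th factor, and put $\Delta x=\sum_ix^{(i)}$.

\begin{proposition}\label{rank}
If $\mc\subset P^q$ is a right $P$-submodule with $(\Delta L)\mc\subset\mc$, then $\rk(P\mc)=\rk\mc$.
\end{proposition}

\begin{proof}
Let $\K$ be the ultrapower of $\C$ along $\omega$. A finite dimensional $\K$-subspace of $P^q\otimes\K$ is represented by a sequence of subspaces $T_n$ of one finite dimensional subspace of $P^q$. Using $T_nF_n$ in the definition, we extend $\rk$ to $\K$-subspaces, with the same properties. We still write $\mc$ for $\mc\otimes\K$. For $w\in L_\K$ put $\eta(w)=\rk(w^{(1)}\mc|\mc)$. From $[y,w]^{(1)}=[\Delta y,w^{(1)}]$ we get
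\begin{equation}\label{eta}
\eta(w+[y,w'])\le\eta(w)+2\eta(w').
\end{equation}

Fix $x\in L$ and $\varepsilon>0$. Choose a finite dimensional $T\subset\mc$, defined over $\C$, with $\rk(\mc|T)\le\varepsilon$. Write $P=U\otimes P'$ and $F_n=F_{1,n}\otimes F_n'$, and choose $a_1,\dots,a_\alpha\in U$ with $T\subset\sum_ia_i\otimes(P')^q$. Let $C\in\N$, and let $W$ be given by Lemma \ref{codim}. Put
\[
g(w,v)=(wa_1v,\dots,wa_\alpha v),\qquad w\in W,\ v\in F_{1,n}.
\]
For subspaces, $g(\cdot,\cdot)$ denotes the span of the values.

We make a greedy choice, as in the tiling argument of \cite{OW}. Let $Y\subset F_{1,n}$ be maximal with $\dim g(W,Y)\ge C\dim Y$. Modulo $g(W,Y)$, every map $g(\cdot,v)$ has rank less than $C$. Choose $v_0$ for which this rank is largest, and let $W_n\subset W$ be the kernel. Consideration of $v_0+\epsilon v$ shows that
\[
g(W_n,F_{1,n})\subset g(W,Y_n),\qquad\text{where }Y_n=Y+\C v_0.
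\]
Also $\dim Y_n\le(\alpha/C+o(1))\dim F_{1,n}$.

It follows that $W_n^{(1)}TF_n\subset W^{(1)}T(Y_n\otimes F_n')$. Modulo $(\Delta W)TF_n$, we may replace each $w^{(1)}$ on the right by $-\sum_{i>1}w^{(i)}$. The result lies in $\sum_ia_iY_n\otimes(W'F_n')^q$, for a finite dimensional $W'\subset P'$ independent of $n$. The dimension of this space is at most $(q\alpha^2/C+o(1))\dim F_n$.

The sequence $(W_n)$ defines a subspace of $W_\K$ of codimension at most $C$, and we have shown that $\eta\le\varepsilon+q\alpha^2/C$ on it. By \eqref{eta} and the choice of $W$, we get $\eta(x)\le3(\varepsilon+q\alpha^2/C)$. Letting $C\to\infty$ and then $\varepsilon\to0$ gives $\eta(x)=0$.

The same holds in each factor. So $\mc+\sum_iL^{(i)}\mc$ has the same rank as $\mc$. It again satisfies the hypothesis, and the result follows by iteration.
\end{proof}

Let $\tau:S^2L\to\E$ be given by $\tau(\sum x\otimes x')=\sum\ad x\,\ad x'$.

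\begin{proposition}\label{quadratic}
If $u\in S^2L$ and $\tau(u)$ has finite rank, then $u=0$.
\end{proposition}

\begin{proof}
Such tensors form an $L$-submodule $N$. Suppose that $N\ne0$. No nonzero $\ad x$ has finite rank, by the first paragraph of the proof of Lemma \ref{codim}. So $\E$ has a primitive quotient $R\supset L$ in which all operators of finite rank vanish.

Put $S=R^{op}\otimes R$. This is a quotient of $U\otimes U$, with $x\mapsto-x$ in the first factor. By polynomial growth we can choose $\omega$ so that $F_n=R(n)\otimes R(n)\subset S$ satisfies the assumptions above. Take $\mc=NP$. The ideal $P\mc$ is stable under commutators in each factor, so it contains $L\otimes L$ and has rank $1$. By Proposition \ref{rank}, $\rk N=1$.

Let $S$ act on $\End(R)$ from the right by $(\varphi\cdot(a\otimes b))(r)=a\varphi(r)b$. Let $\mathcal X_j$ be the submodule generated by $\Hom(R,R_j)$, with $\mathcal X_{-1}=0$. For $u=\sum x\otimes x'\in N$ we have $\sum xx'=0$ in $R$. Hence $\sum x[y,x']=-\frac12\tau(u)y$ ranges over a finite dimensional space as $y$ ranges over $L$. Move $x'$ to the left in $\s um xy_1\cdots y_jx'$. The term without commutators vanishes. In each other term, either $x$ and a single $y_i$ combine into that finite dimensional space, or at least two of the $y_i$ merge into one element of $L$. Therefore $\Hom(R,R_j)\cdot N\subset\mathcal X_{j-1}$.

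We claim that $\dim\varphi F_n=o(\dim F_n)$ for all $\varphi\in\mathcal X_j$. The elements with this property form a submodule, so we may assume that $\varphi\in\Hom(R,R_j)$. Choose a finite dimensional $T\subset N$ with $\rk T>1-\varepsilon$. By induction on $j$ we have $\dim\varphi TF_n=o(\dim F_n)$. So $\dim\varphi F_n\le(\varepsilon+o(1))\dim F_n$, and the claim follows.

Since $R=R_m$, the claim applies to the identity map of $R$. This contradicts the faithfulness of the action of $S$ on $R$.
\end{proof}

We next enlarge the scalars.

\begin{definition}
A \emph{scalar functor} is a linear functor $\Theta$ on vector spaces with natural bilinear products $\bx:\Theta(V)\times\Theta(W)\to\Theta(V\otimes W)$. These are required to be associative, to be commutative with respect to the flip, and to have a unit in $\Theta(\C)$. An element is \emph{$\bx$-nilpotent} if one of its $\bx$-powers vanishes.
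\end{definition}

A scalar functor is exact, because exact sequences of vector spaces split. It extends multilinear maps and preserves identities between them. The $\bx$-nilpotent elements are closed under sums, linear maps and $\bx$-multiples.

From now on we fix $\omega$ such that
\begin{equation}\label{scale}
\ell_{n+c}/\ell_n\to1,\qquad\ell_{cn}=o(\ell_n^2)\qquad\text{for all }c\in\N.
\end{equation}
To find it, let $d=\limsup\log\ell_n/\log n$, so that $1\le d<\infty$. For each $n'$ with $\ell_{n'}\ge(n')^{2d/3}$, put $c=\lfloor\sqrt{n'}\rfloor$. Some $n\in[n',2n']$ has $\ell_{n+c}/\ell_n\le\ell_{3n'}^{1/c}$. Let $\omega$ be concentrated on these $n$.

The \emph{rank} of a polynomial map is the dimension of the span of its values. Let $\Phi_r(W)$ be the space of sequences of homogeneous polynomial maps $f_n:L(n)\to W$ of degree $r$, modulo the sequences of rank $o(\ell_n^r)$. With the pointwise tensor product, $\Phi=\bigoplus_{r\ge0}\Phi_r$ is a scalar functor. The space $\Phi_0(W)$ is the ultrapower of $W$, and $\Phi_r(\C)=0$ for $r>0$. We put
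\[
\G=\Phi(L),\qquad\G_+=\bigoplus_{r>0}\Phi_r(L).
\]
Thus $\G$ is a graded Lie algebra containing $L$. An operator of finite rank on $L$ annihilates $\G_+$.

\begin{lemma}\label{phi}
\emph{(a)} If $a\ne0$ and $b\ne0$, then $a\bx b\ne0$.

\emph{(b)} If $b_1,\dots,b_j\in\Phi(W)$ are nonzero and homogeneous of distinct degrees, then the products $b_{i_1}\bx\cdots\bx b_{i_k}$ are linearly independent.

\emph{(c)} Let $f\in\Phi(\Hom(V^{\otimes p},W))$ vanish on $\Phi_0(V)^p$. Then $f$ vanishes on $\Phi(V)^p$, and $f\in\Phi(\{\text{small maps}\})$. For $p=1$, the last conclusion also holds if $f$ vanishes on $\Phi_1(V)$.
\end{lemma}

\begin{proof}
We may assume that all elements are homogeneous.

(a) The rank is also the dimension of the span of the coordinate polynomials. A monomial of degree $r$ has at most $2^r$ factorizations into two monomials. Leading monomials therefore give $\rk(a_n\otimes b_n)\ge2^{-r}\rk a_n\rk b_n$, where $r$ is the total degree.

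(b) Order the $b_i$ by degree. For each $n$, split the flag formed by the spans of the values of $b_1,\dots,b_i$. The projections onto the summands define $\pi_i\in\Phi_0(\End W)$ with $\pi_ib_{i'}=\delta_{ii'}b_i$. Now use (a).

(c) Let $y_i\in\Phi_{r_i}(V)$, and expand the $y_i$ in monomials. The rank of $f(y_1,\dots,y_p)$ is at most $\ell_n^{\sum r_i}$ times the largest rank of $f_n$ at a point of $V^p$. This proves the first assertion.

Write the span of the values of $f_n$ as $E_0\oplus E_1$, where $E_0$ consists of its small members. By Lemma \ref{separate}, $f_n$ has rank at least $\dim E_1$ at some point. This proves the second assertion.

For $p=1$, repeated use of Lemma \ref{separate} gives a subspace $Y\subset V$ of dimension $\ell_n$ such that $E_1\otimes Y\to W/E_0(V)$ is injective. Let $v_n:L(n)\to Y$ be an isomorphism. If $f(v)=0$, then the $E_1$-component of $f$ vanishes by (a).
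\end{proof}

We shall use the following observation. In any scalar functor,
\begin{equation}\label{three}
b\bx b\bx b'\text{ is a linear image of }b\bx(b\bx b'+b'\bx b).
\end{equation}
Indeed, $1-(12)$ and $1+(23)$ generate the unit left ideal of $\C[S_3]$.

\begin{lemma}\label{nondeg}
No nonzero element of $\Phi(S^2L)$ annihilates $\G_+$ through $\tau$. If $b,b'\in\G$ are nonzero and commute, then $[b,[b',\G_+]]\ne0$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{phi}(c) and Proposition \ref{quadratic}. For the second, $b\bx b'+b'\bx b\ne0$ by \eqref{three} and Lemma \ref{phi}(a).
\end{proof}

Let $z\in\Phi_1(L)$ be given by the inclusions $L(n)\subset L$.

\begin{proposition}\label{inner}
The element $z$ lies in a graded $L$-stable abelian inner ideal $B$ of $\G_+$.
\end{proposition}

\begin{proof}
The $n$th term of $(\ad z)^k$ has rank at most $\dim\E(kn)$, and $\ell_n\ge n$. So $(\ad z)^k=0$ for large $k$. By Lemma \ref{jordan}(a) there is a nonzero homogeneous $b\in\G_+$ with $(\ad b)^3\G=0$. The abelian inner ideal $B_0=[b,[b,\G]]$ contains nonzero homogeneous elements of infinitely many degrees, by Lemma \ref{nondeg}.

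\medskip\noindent{\bf Claim.} Let $\varphi(b_1,\dots,b_k;y_1,\dots,y_p)$ be a multilinear Lie polynomial with $p\ge1$. If it vanishes for all $b_i\in B_0$ and $y_j\in\G$, then it vanishes for all $b_i\in Uz$ and $y_j\in\G_+$.

\medskip
For $u\in L^{\otimes k}$, let $\varphi_u$ be the corresponding $p$-linear map on $L$. The tensors $u$ with $\varphi_u$ small form an $L$-submodule $N$. Take nonzero homogeneous $b_1,\dots,b_k\in B_0$ of distinct degrees. By Lemma \ref{phi}(c), we have $b_1\bx\cdots\bx b_k\in\Phi(N)$. By Lemma \ref{phi}(b), no nonzero element of $\C[S_k]$ annihilates $N$.

Put $q=k!$ and $e_u=(\sigma u)_{\sigma\in S_k}\in(L^{\otimes k})^q\subset P^q$. Apply Proposition \ref{rank} to $\mc=e_NP$, with $M_i=L$ and $F_{i,n}=L(n)$. Under commutators in the separate factors, $e_N$ generates all of $(L^{\otimes k})^q$. This follows from the preceding paragraph and the simplicity of $L^{\otimes k}$. Since $[X,L(n)]+X=L(n+1)$, we get $\rk\mc=q$.

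Given $\varepsilon>0$, choose a finite dimensional $N_0\subset N$ with $\rk e_{N_0}>q-\varepsilon$. Apply the surjection $(t_\sigma)\mapsto\sum\sigma^{-1}t_\sigma$ to $e_{N_0}F_n$. We find that the tensors
\begin{equation}\label{main-term}
\sum_{\sigma\in S_k}(\ad z_{\sigma1}\otimes\cdots\otimes\ad z_{\sigma k})u,\qquad z_i\in L(n),\ u\in N_0,
\end{equation}
span a subspace of codimension at most $(\varepsilon+o(1))\ell_n^k$ in $L(n+c)^{\otimes k}$, for any large fixed $c$.

The tensor \eqref{main-term} differs from $z_1\cdots z_k\cdot u$, formed with the diagonal action, by terms in which two of the $z_i$ act on the same factor. By \eqref{scale}, these terms span a space of dimension $o(\ell_n^k)$.

Now let $y_j$ range over a space of dimension at most $\ell_n^{r_j}$, where $r_j\ge1$, and put $r=k+\sum r_j$. We have $\varphi_{z_1\cdots z_k\cdot u}=z_1\cdots z_k\cdot\varphi_u$. Distribute the $z_i$ over the value and the arguments of $\varphi_u$. Since $\varphi_u$ is small, the resulting values span a space of dimension $O(\ell_n^{r-1})$. Altogether, the values of $\varphi$ with all $b_i\in L(n+c)$ span a space of dimension at most $(\varepsilon+o(1))\ell_n^r$. This proves the claim.

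\medskip
Consider the smallest set of multilinear Lie monomials that contains the variables $b_i$ and is closed under $(w,w')\mapsto[[w,y],w']$. Let $B$ be the span of their values for $b_i\in Uz$ and $y_j\in\G_+$. The claim applies to $[[w,w'],y]$ and gives $[[B,B],\G_+]=0$. So $[B,B]=0$ by Lemma \ref{nondeg}. The remaining properties hold by construction.
\end{proof}

Let $V$ be the Jordan pair \eqref{pair} of $B\subset\G_+$. It is graded, and $L$ acts on it by derivations.

\begin{lemma}\label{nonpi}
The pair $V$ is strongly prime. If $0\ne b\in B$ is homogeneous, then no nonzero graded ideal of $V_b$ is PI.
\end{lemma}

\begin{proof}
By Lemma \ref{nondeg}, $Q_{b,b'}\ne0$ for all nonzero $b,b'\in B$. If $0\ne y\in V^-$, then $Q_by\ne0$ for some $b$. Together with \eqref{fund}, these two facts show that $V$ and $V_b$ are nondegenerate, and that any two nonzero ideals in either of them meet. So both are strongly prime.

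Suppose that a nonzero graded ideal of $V_b$ is PI. By Lemma \ref{jordan}(c), it has a nonzero homogeneous central element $\gamma$. Nondegeneracy implies that $\gamma$ is not nilpotent. On this ideal we have $U_{\gamma^2,\gamma^2}=U_{\gamma,\gamma^3}$. Composing with $U_\gamma$ gives $U_{\gamma^3,\gamma^3}=U_{\gamma^2,\gamma^4}$ on $V_b$.

The elements $b_j=Q_b\gamma^j$ are nonzero and homogeneous of distinct degrees. By \eqref{fund} and Lemma \ref{nondeg},
\[
2b_3\bx b_3=b_2\bx b_4+b_4\bx b_2.
\]
This contradicts Lemma \ref{phi}(b).
\end{proof}

\begin{proposition}\label{envelope}
There is a primitive algebra $A$, generated by $1$ and a finitely generated perfect Lie algebra $\hL$, such that $\hL/(\hL\cap\C)\cong L$ and the adjoint action on $A$ factors through $\E$. The algebra $A$ has finite GK dimension, and $\E$ contains no nonzero operator of finite rank.
\end{proposition}

\begin{proof}
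Take $I$ from Lemma \ref{jordan}(d). It is graded, since it is stable under the degree derivation. Let $\mathcal A$ be the subalgebra generated by $I$ in the universal envelope of $V$. Let $\mathcal A_\pm$ be its subalgebra generated by $I^\pm I^\mp$. The algebra $L$ acts on all of these by derivations.

For $r\in\mathcal A_+$, $x\in I^+$ and $y\in I^-$ we have
\[
[r,xy]=(rx+xr^*)y-x(r^*y+yr)\in I^+I^-.
\]
The identity $[r,ww']=[rw,w']+[w'r,w]$ then gives $[\mathcal A_+,\mathcal A_+]\subset I^+I^-$.

Let $\mathcal F\subset U$ consist of the elements acting on $L$ with finite rank. It annihilates $\G_+$. Take $u\in\mathcal F$, and write $w=u(xy)=\sum x_iy_i$ using the coproduct. Then $\sum[x_i,y_i]=u[x,y]=0$, for suitable lifts to $\G_+$. So the corresponding inner derivation of $V$ vanishes. This says that
\[
wx'+x'w^*=0,\qquad y'w+w^*y'=0\qquad(x'\in V^+,\ y'\in V^-).
\]
Hence $w$ commutes with $x'y'$. We have proved the identity
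\begin{equation}\label{diffid}
[u([a,b]),c]=0,\qquad u\in\mathcal F,\quad a,b,c\in\mathcal A_+.
\end{equation}
The same argument proves it for $\mathcal A_-$.

Give $\mathcal A$ the grading in which $I^\pm$ has degree $\pm1$. Choose a graded ideal that is maximal subject to meeting $I$ trivially. It is prime, because $I$ is strongly prime. By Lemma \ref{prime}(a), it contains an $L$-stable graded prime ideal. Let $\mathcal P_\pm$ be the image of $\mathcal A_\pm$ modulo that ideal. These algebras are prime.

Both are noncommutative. For example, let $0\ne b\in I^+$ be homogeneous. The image of $I^-$ in $V_b$ is a quotient of the Jordan subalgebra $bI^-$ of $\mathcal P_+$, and Lemma \ref{nonpi} applies.

Moreover $L$ acts nontrivially on at least one of them. Otherwise $(Dx)yx'=xy(Dx')$ in the prime quotient, for all $D\in L$, $x,x'\in I^+$ and $y\in I^-$. Using this twice gives $([D,D']x)yx'=-xy([D,D']x')$. So $(Dx)yx'=0$ for $D\in[L,L]=L$, and $L$ annihilates $I^+$. This is impossible, since $\ad X$ has no common kernel on $L$, and hence none on $\G$.

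Let $\mathcal P$ be one of $\mathcal P_\pm$ with nontrivial action, and let $\mathcal Q,\mathcal C$ be as in Lemma \ref{prime}. For $x\in L$, \eqref{standing} gives an element $u\in x^{m+1}+U_m$ of $\mathcal F$. If $x$ were not inner in $\mathcal Q$, then \eqref{diffid} and Lemma \ref{prime}(c) would give the identity $[[a,b],c]=0$. Then $\mathcal P$ would be commutative. So $L$ acts by inner derivations of $\mathcal Q$.

Since $L_{\mathcal C}$ is simple and infinite dimensional, $\mathcal P\mathcal C$ is infinite dimensional over $\mathcal C$. A nonzero left $\mathcal P\mathcal C$-submodule of $\mathcal Q$ is faithful, so it too is infinite dimensional. By Lemma \ref{prime}(b), it follows that a map $p\mapsto\sum c_jpd_j$ with central values on $\mathcal P$ has $\sum c_j\otimes d_j=0$. Otherwise, in a shortest expression, the $\mathcal C$-span of the $c_j$ would be such a submodule.

An element $u\in\mathcal F$ acts on $\mathcal Q$ as $p\mapsto\sum a_ipb_i$. Apply the last remark to \eqref{diffid}, viewed as a function of $a$. We get $\sum a_i\otimes bb_i=\sum a_ib\otimes b_i$ for all $b\in\mathcal P$. In a shortest expression the $b_i$ span a left submodule, so $\sum a_i\otimes b_i=0$. Thus $\mathcal F$ annihilates $\mathcal Q$.

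Let $\hL$ be the derived algebra of $\{p\in\mathcal Q\mid\ad p\in L\}$. It is a perfect central extension of $L$, and so it is finitely generated. The unital $\C$-algebra generated by $\hL$ has a simple module on which $\hL$ acts nontrivially. Let $A$ be its image in the endomorphisms of that module, and replace $\hL$ by its image. Then $\mathcal F$ annihilates $A$, and therefore $L$. This proves everything except the growth of $A$.

Since $A\otimes A^{op}$ acts faithfully on $A$, the map $x\mapsto x\otimes1-1\otimes x$ induces a homomorphism $\delta:\E\to A\otimes A^{op}$. Choose $\chi\in A^*$ with $\chi(1)=1$. The map $(\mathrm{id}\otimes\chi)\delta$ sends a word in the generators to the corresponding word in $A$ plus shorter words. So $A$ grows no faster than $\E$.
\end{proof}

We identify $\Phi_r(\hL)$ with $\Phi_r(L)$ for $r>0$, and compute products in $\Phi(A)$.

\begin{lemma}\label{square}
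We have $z^2=0$. There is $z'\in\Phi(\hL)[[s]]$ with $z'^2=0$ such that, for every $j\ge1$, the element
\[
h_j=(zz')^j-(z'z)^j
\]
is nonzero and lies in $\Phi_{2j}(\hL)[[s]]$.
\end{lemma}

\begin{proof}
Since $z\in B$, the operator $(\ad z)^3$ annihilates $\G_+$. It vanishes in $\Phi(\E)$, by Lemma \ref{phi}(c) and Proposition \ref{envelope}. Applying $\delta$ gives
\[
z^3\bx1-3z^2\bx z+3z\bx z^2-1\bx z^3=0.
\]
Hence $z^2=0$ by Lemma \ref{phi}(b).

Suppose that $(zy)^j=0$ for some $j$ and all $y\in\Phi_0(\hL)$. After linearization, Lemma \ref{phi}(c) extends this to all $y\in\Phi(\hL)$. Then $V_z$ is nil of bounded index, contrary to Lemma \ref{nonpi}. So for each $j$ there is $y_j\in\Phi_0(\hL)$ with $(zy_j)^j\ne0$. For each $n$, take a generic linear combination of the $n$th terms of $y_1,\dots,y_n$. Semicontinuity of rank shows that the resulting $y$ has $(zy)^j\ne0$ for all $j$.

Put $z'=\exp(s\ad y)z$ and $a=[z,z']$. Then
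\[
h_j=2(-1)^{j-1}s^{2j-1}(zy)^{2j-1}z+O(s^{2j})\ne0.
\]
Finally $h_j=2^{1-j}[(\ad a)^{j-1}z,z']$ lies in $\Phi_{2j}(\hL)[[s]]$.
\end{proof}

With $a=[z,z']$, we have $a^j=h_j$ for odd $j$. So all powers of $a$ are nonzero. Lemma \ref{phi}(b), applied to the lowest coefficients in $s$, shows that the products $h_{j_1}\bx\cdots\bx h_{j_k}$ are linearly independent, and likewise the products $a^{j_1}\bx\cdots\bx a^{j_k}$.

The next lemma is an algebraic version of a partition of unity.

\begin{lemma}\label{bump}
For $N,k\in\N$ there are a commutative algebra $\Lambda_k$ and elements $\lambda\in\Lambda_k$, $p_i\in t\Lambda_k[t]$, $\pi_i\in\Lambda_k[t]$, $1\le i\le N$, such that
\[
p_ip_j=\pi_ip_j=0\quad(i\ne j),\qquad\sum_i\pi_i=\lambda,
\]
and such that $\lambda^k\prod_{i=1}^N\prod_{\nu=1}^kp_i(t_{i\nu})^4\ne0$ for independent variables $t_{i\nu}$.
\end{lemma}

\begin{proof}
Take variables $t_{i\nu}$ with $\nu\le4k$, and put
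\[
D=\prod_{i,\nu}t_{i\nu}\prod_{i<j}\prod_{\nu,\mu}(t_{i\nu}-t_{j\mu}).
\]
After $D$ is inverted, Lagrange interpolation gives polynomials $\epsilon_i(u)$ with $\sum_i\epsilon_i=1$ and $\epsilon_i(t_{j\mu})=\delta_{ij}$. Their coefficients are symmetric in each group $t_{i1},\dots,t_{i,4k}$. Choose $M$ so that every $D^{M-1}\epsilon_{j_1}(u_1)\cdots\epsilon_{j_k}(u_k)$ is a polynomial.

Let $p_i,\pi_i$ be polynomials of sufficiently large degree with indeterminate coefficients and with $p_i(0)=0$. Put $\lambda=\sum_i\pi_i(0)$. On the polynomial ring in these coefficients, define a linear form by
\[
\prod_{i,\nu}p_i(t_{i\nu})\prod_{\mu=1}^k\pi_{j_\mu}(u_\mu)\longmapsto D^M\prod_{\mu=1}^k\epsilon_{j_\mu}(u_\mu),
\]
and by zero in all other multidegrees. The symmetries make it well defined. It vanishes on the ideal generated by the coefficients of the required relations. Let $\Lambda_k$ be the quotient by this ideal. The form sends $\lambda^k\prod p_i(t_{i\nu})$ to $D^M$, which stays nonzero when variables in the same group are identified.
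\end{proof}

Give $\widetilde A=A\times A^{op}$ the exchange involution $*$, and embed $\hL$ by $x\mapsto(x,-x)$. Write $\{w\}=w-w^*$.

\begin{proposition}\label{ideal}
For all $y_1,\dots,y_r\in\hL$ we have $[\{y_1\cdots y_r\},\hL]\subset\hL$ in $\widetilde A$.
\end{proposition}

\begin{proof}
Put $N=4r+3$, and consider the scalar functor
\[
\Theta(W)=\prod_{k\in\N}\big(\Phi(W)[[s]]\otimes\Lambda_k\big).
\]
In $\Theta(\widetilde A)$ put $e=zz'$. Then $ee^*=e^*e=0$, $\{e^j\}=h_j$ and $a=\{e\}$. We now write $p_i$ for $p_i(e^2)$ and $\pi_i$ for $\pi_i(a^2)$, and call $p_i,p_i^*$ the \emph{letters at site $i$}. The product of two different letters is zero. The element $\pi_i$ annihilates the letters at all other sites, and $\sum\pi_i=\lambda$.

Let $\Theta'$ be any scalar functor of the form $W\mapsto\Theta(\Map(\Omega,W))$, with $\Omega$ a nonempty set and pointwise products. Put
\[
\mk=\Theta'(\hL),\qquad\mathcal T=\{w\in\Theta'(\widetilde A)\mid\{w\}\in\mk\}.
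\]
Then $[\mk,\mathcal T]\subset\mathcal T$, and $\mathcal T$ contains all positive powers of letters. Since $[v,\{w\}]=[v,w]-[v,w^*]$, we have
\begin{equation}\label{rule}
[v,w]\in\mathcal T\qquad\text{if }v,w\in\mathcal T\text{ and }vw^*=w^*v=0.
\end{equation}

\medskip\noindent\emph{Step 1: paths.} Let $p,q$ be letters at different sites, and let $x\in\mk$. From
\begin{equation}\label{double}
[\{p^i\},[\{q^j\},x]]=-\big\{\{p^i\}x\{q^j\}\big\}
\end{equation}
we get $\{p^i\}x\{q^j\}\in\mathcal T$. Taking the commutator with $\{p\}$ gives $(p^{i+1}+(p^*)^{i+1})x\{q^j\}\in\mathcal T$. So $p^ix\{q^j\}\in\mathcal T$ for $i\ge2$. In the same way $p^ixq^j\in\mathcal T$ for $i,j\ge2$.

A \emph{path} is a word $q_1^{i}x_1q_2^4x_2\cdots q_{k-1}^4x_{k-1}q_k^{j}$ with $x_\nu\in\mk$, with letters $q_\nu$ at distinct sites, and with $i,j\ge2$. Cut a path in the middle of an interior factor $q_\nu^4$, obtaining paths $v',v''$. Then $v'v''=[v',v'']$, and \eqref{rule} applies. By induction, all paths lie in $\mathcal T$.

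\medskip\noindent\emph{Step 2: nonvanishing.} A bar denotes the image modulo the center of $\hL$. We have $\delta((\ad a)^{3^m})=(a\bx1-1\bx a)^{3^m}\ne0$. By Lemma \ref{phi}(c), there is $x\in\Phi_0(\hL)$ such that $f=(\ad a)^{3^m}x$ has $\bar f\ne0$. The element
\[
b_0=\lambda\bx\bar f\bx\overline{\{p_1^4\}}\bx\cdots\bx\overline{\{p_N^4\}}
\]
is not $\bx$-nilpotent. This follows from Lemma \ref{bump}, the independence of the products of the $h_j$, and Lemma \ref{phi}(a).

We construct a path $c$ through all $N$ sites, with $x_\nu\in\Phi_0(\hL)$, such that $b_0\bx\overline{\{c\}}$ is not $\bx$-nilpotent. Start with $p_1^4$. Suppose that $v$ has been constructed, and let $q$ be a letter at an unused site. The elements $b=\overline{\{v\}}$ and $b'=\overline{\{q^4\}}$ commute. By \eqref{three} and Proposition \ref{quadratic}, $b_0\bx g$ is not $\bx$-nilpotent, where $g=\ad b\,\ad b'\in\Theta(\E)$.

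The element $g$ involves only countably many homogeneous elements of $\Phi(\E)$. For each $n$, take the span of the values of the $n$th terms of the first $n$ of them. By Lemma \ref{separate}, evaluation at some point of $L$ is injective on this span, and so it has a left inverse. This gives $x\in\Phi_0(L)$ and $\kappa\in\Phi_0(\Hom(L,\E))$ with $\kappa(g(x))=g$. Hence $b_0\bx g(x)$ is not $\bx$-nilpotent.

As in \eqref{double}, $g(x)$ is a sum of four terms $\pm\overline{\{\tilde v\}}$. Each $\tilde v$ is a path obtained by extending $v$ or its reverse to the new site. One of them has the required property, and the construction continues.

\medskip\noindent\emph{Step 3: commutators with $\{c\}$.} Let $y_1,\dots,y_r\in\mk$ annihilate, on both sides, the letters at one interior site of $c$. Cut $c=v'v''$ at that site, and put $w=y_1\cdots y_r$. We have $y_iv'=[y_i,v']$ and $v''y_i=[v'',y_i]$. Repeating this gives $wv',v''w\in\mathcal T$. By \eqref{rule},
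\[
[w,c]=[wv',v'']-[v',v''w]\in\mathcal T.
\]
The same holds for $w^*$. Therefore
\begin{equation}\label{comm}
[\{y_1\cdots y_r\},\{c\}]\in\mk.
\end{equation}

\medskip\noindent\emph{Step 4: localization.} Put $\mm_j=(\ad a)^j\mk$. In $\C[\alpha,\beta]$, the monomial $\beta^{3j}$ lies in the ideal generated by $(\alpha+\beta)^j$ and $\alpha^j\beta^j$. The Leibniz rule thus gives $[\mk,\mm_{3j}]\subset\mm_j+[\mm_j,\mm_j]$. Also $[\mk,[\mm_j,\mm_j]]\subset[\mk,\mm_j]$. So any element $y$ obtained from $f$ by at most $m$ commutators with elements of $\mk$ lies in $\mm_1+[\mm_1,\mm_1]$.

Let $\alpha$ and $-\beta$ now denote left and right multiplication by $a$. For odd $j$, the operator $\alpha^j+\beta^j=\ad h_j$ preserves $\mk$. We have
\[
\alpha^{2j+1}+\beta^{2j+1}=(\alpha+\beta)\big((2j+1)(-\alpha\beta)^j+\text{lower powers of }\alpha\beta\big),
\]
with coefficients in $\C[\alpha+\beta]$. By induction, the product of $\alpha+\beta$ with any symmetric polynomial in $\alpha,\beta$ preserves $\mk$. Hence $\pi_ix\pi_j+\pi_jx\pi_i\in\mk$ for $x\in\mm_1$. Summing over $i$ and $j$, we see that $\lambda^2x$ is a sum of elements of $\mk$, each annihilating the letters at all but two sites.

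So for $y$ as above, $\lambda^4y$ is a sum of elements of $\mk$, each annihilating the letters at all but four sites. The path $c$ has $4r+1$ interior sites. By \eqref{comm} and the pigeonhole principle,
\begin{equation}\label{last}
\lambda^{4r}[\{y_1\cdots y_r\},\{c\}]\in\mk
\end{equation}
whenever each $y_i$ is obtained from $f$ by at most $m$ commutators.

\medskip\noindent\emph{Step 5: descent.} Define an $L$-module map $\mu:\hL^{\otimes(r+1)}\to\widetilde A/\hL$ by
\[
\mu(y_1\otimes\cdots\otimes y_r\otimes y)=[\{y_1\cdots y_r\},y]+\hL.
\]
Let $\mathcal N$ be the largest subspace of $\ker\mu$ stable under the separate actions of $L$ on the first $r$ factors. It is stable under the diagonal action, so it is a $U^{\otimes(r+1)}$-submodule.

Take $\Omega=\hL^{mr}$, and use the coordinate projections $\Omega\to\hL$ as the elements of $\mk$ in the commutators of \eqref{last}. The action on $\hL$ factors through $\E=\E_m$, and $\Theta$ is exact. So \eqref{last} says that
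\[
\lambda^{4r}\bx f^{\bx r}\bx\{c\}\in\Theta(\mathcal N).
\]
By Step 2, this element has nonzero image in $\Theta(L^{\otimes(r+1)})$. Hence $\mathcal N$ maps onto the simple module $L^{\otimes(r+1)}$. Acting once by $L$ on each factor kills the kernel of this projection. Since $\hL$ is perfect, we get $\mathcal N=\hL^{\otimes(r+1)}$. Thus $\mu=0$.
\end{proof}

We can now assemble the proof.

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (1) implies (2). In case (3)(a), $L$ lies in the ring of differential operators on the variety. In case (3)(b), let $A^1$ be the unital hull of $A$. The adjoint action embeds $L$ in a quotient of $A^1\otimes(A^1)^{op}$. So (3) implies (1).

Assume (2). We may suppose that $L$ is a quotient of a finitely generated Lie subalgebra of a unital algebra $R$ of finite GK dimension. Then $\E$ is a quotient of a subalgebra of $R\otimes R^{op}$, so it has polynomial growth. If $\dim L<\infty$, then $L$ consists of the invariant vector fields on its adjoint group. Otherwise Lemma \ref{dichotomy}, applied to $\E$, gives either (3)(a) or \eqref{standing}.

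Assume \eqref{standing}. Let $A_0$ be the subalgebra of $\widetilde A$ generated by $\hL$, without adjoining a unit. It is finitely generated and has finite GK dimension. Its skew elements are spanned by the elements $\{y_1\cdots y_r\}$, so $\hL$ is a Lie ideal among them by Proposition \ref{ideal}.

Let $A_1$ be the quotient of $A_0$ by a maximal $*$-ideal. The image of $\hL$ in $A_1$ is a nonzero perfect Lie algebra whose quotient by its center is $L$. Either $A_1$ is simple, or $A_1=A_2\times A_2^{op}$ with $A_2$ simple and with the exchange involution. The centroid of the simple algebra is $\C$, since its dimension is countable. By Lemma \ref{classical}(b) and perfectness, the image of $\hL$ equals $[K,K]$ in the first case and $[A_2,A_2]$ in the second. This proves (3)(b).

Finally, in case (a), choose a point where some field of $L$ does not vanish. The fields of $L$ vanishing there form a proper subalgebra of finite codimension, and Lemma \ref{classical}(a) applies.
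\end{proof}

\section{Proof of Theorem \ref{bounded}}

Let $M$ be the given module, with components of dimension at most $k$, and put $R=U/\operatorname{Ann}M$. We apply Lemma \ref{dichotomy}. In case (ii), $R$ has polynomial growth, and Theorem \ref{main} gives the result.

In case (i), the Poisson domain $O$ inherits the $\Z^d$-grading. Let $O^0$ be its component of degree zero. The component of degree zero of $R$ embeds in a product of matrix algebras of size at most $k$. By the Amitsur--Levitzki theorem, it satisfies
\[
\sum_{\sigma\in S_{2k}}\operatorname{sgn}(\sigma)\,[r_{\sigma1},r_{\sigma2}]\cdots[r_{\sigma(2k-1)},r_{\sigma(2k)}]=0.
\]
Passing to symbols, we see that the Pfaffian of the Poisson brackets of any $2k$ elements of $O^0$ vanishes.

A real linear form that is nonnegative on the support of $L$ must vanish on it. Otherwise the positive part of $L$ would be a nonzero ideal, and $L$ would be finitely generated, positively graded and perfect, which is impossible. So the support of $O$, which is the monoid generated by the support of $L$, is a group. It follows that the fraction field of $O$ is generated by at most $d$ elements over the fraction field of $O^0$. Hence the matrix of Poisson brackets of a basis of $L$ has finite rank over $O$.

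Since $O$ has countable dimension, it has a character $\chi:O\to\C$ that is nonzero on $L$. The alternating form $\chi([x,y])$ on $L$ is then nonzero and of finite rank. Its kernel is a proper subalgebra of finite codimension. By Lemma \ref{classical}(a), $L$ is finite dimensional or of Cartan type. \qed

\end{document}
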